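\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,pdfborder={0 0 0}]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\crit}{{2^\star}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathfrak r}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}[section]
\numberwithin{equation}{section}

\title[Isolated singularities with smooth or polynomial curvature]{Isolated singularities of the conformal scalar curvature equation with smooth or polynomial curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the positive solutions of $-\Delta u=K(x)u^{(n+2)/(n-2)}$ in a punctured ball of $\R^n$. For constant $K$, Caffarelli, Gidas and Spruck proved that $u=O(|x|^{-(n-2)/2})$ and that a singular solution is asymptotic to a Fowler solution. In every dimension $n\ge3$, we determine exactly which second order Taylor polynomials of $K$ guarantee each of these two conclusions. In particular, the upper bound fails for a {\em polynomial} $K$ if and only if $n\ge6$; for $n\geq7$ it fails for $K=1-x_1^4-x_2^2-\dots-x_n^2$. The earlier counterexamples had a coefficient of class $C^1$ which was built along with the solution. Ours have a new profile: an infinite chain of bubbles under tension, accumulating at the singularity. We also show that, for $n\ge6$, no growth rate is valid for all $K\in C^\infty$, and that, for $n\ge7$, multi-bump singularities occur at every nondegenerate critical point of $K$ with $\Delta K<0$.
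\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\ge3$ and put $m:=(n-2)/2$, $\crit:=2n/(n-2)$ and $p:=\crit-1$. The extremals of the Sobolev inequality are the multiples of the {\em bubbles}
$$U_{\xi,\eps}(x):=\eps^{-m}U\Big(\frac{x-\xi}{\eps}\Big),\qquad U(y):=c_n(1+|y|^2)^{-m},\qquad c_n:=(n(n-2))^{m/2}.$$
By Caffarelli--Gidas--Spruck \cite{CGS}, a positive solution of
\begin{equation}\label{flat}
-\Delta u=u^p\quad\text{in }\R^n\setminus\{0\}
\end{equation}
is either a bubble or a {\em Fowler solution} $|x|^{-m}\psi(-\log|x|)$, where $\psi$ is a positive periodic (possibly constant) solution of $\psi''=m^2\psi-\psi^p$. Moreover, the Fowler solutions model all the non-removable isolated singularities of this equation (see also \cite{KMPS}).

This paper is about the conformal scalar curvature equation
\begin{equation}\label{eq}
-\Delta u=K(x)\,u^p\quad\text{in }B(0,R)\setminus\{0\},\qquad K(0)=1 .
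\end{equation}
By a {\em solution} we mean a positive $C^2$ solution for some $R>0$. The basic problem is to find out for which $K$ the theorem of \cite{CGS} survives, starting with its key estimate
\begin{equation}\label{ub}
\limsup_{x\to0}|x|^{m}u(x)<\infty .
\end{equation}
We shall meet three kinds of singular behaviour. The names of the first two are taken from C\^irstea--Robert \cite{CR} and C\^irstea--Robert--V\'etois \cite{CRV}.

$\bullet$ A solution is of {\bf (CGS) type} if its quotient by some Fowler solution tends to $1$ at the origin.

$\bullet$ It is of {\bf (MB) type} (``Multi-Bump'') if
$0=\liminf_{x\to0}|x|^mu(x)<\limsup_{x\to0}|x|^mu(x)<\infty$.

$\bullet$ It is of {\bf (BC) type} (``Bubble Chain'') if there are $\xi_j\to0$ and $\eps_j>0$ such that
$$\eps_j=o(|\xi_j-\xi_{j+1}|),\quad |\xi_j-\xi_{j+1}|=o(|\xi_j|),\quad\text{and}\quad \frac12\sum_jU_{\xi_j,\eps_j}\le u\le2\sum_jU_{\xi_j,\eps_j}\ \text{ near }0 .$$
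Such a solution violates \eqref{ub}.

\smallskip
Chen--Lin \cite{CL97,CL99} showed that singular solutions are of (CGS) type when $|\nabla K(x)|\asymp|x|^{\ell-1}$ with $\ell\ge m$, and gave radial (MB) examples when $\ell<m$. Lin \cite{Lin} treated $\ell<m$ under additional hypotheses. Taliaferro--Zhang \cite{TZ06}, following \cite{Z}, obtained (CGS) asymptotics under a flatness condition, which every $K\in C^2$ satisfies if $n\le5$, but which forces $\nabla^2K(0)=0$ if $n\ge6$. In \cite{CRV}, radial multi-bump solutions of a Hardy--Sobolev equation were constructed and used to test the Chen--Lin condition. On the negative side, \eqref{ub} fails for some continuous $K$ if $n\geq3$ (Taliaferro--Zhang \cite{TZ03}), for some Lipschitz $K$ if $n\ge5$ (Leung \cite{Le}), and for some $K\in C^1$ if $n\ge6$ (Taliaferro \cite{T}) or $n=5$ (Du--Yang--Yang \cite{DYY}). In these examples $K$ is adjusted near each of infinitely many peaks, which is impossible for an analytic $K$. To our knowledge, it was open whether \eqref{ub} holds for all smooth $K$, or for all analytic $K$. We show that it fails even for polynomials. We write $x=(x_1,x')\in\R\times\R^{n-1}$.

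\begin{theorem}\label{T0}
Let $n\ge6$, let $N>2(n-2)/(n-4)$ be an integer, and let $K(x)=1-x_1^N-|x'|^2$. Then \eqref{eq} has a (BC) solution with $u(\xi_j)\asymp|\xi_j|^{-N(n-2)/4}$.
\end{theorem}

This is one case of the following result, which solves the problem above for all second order Taylor polynomials in all dimensions. Let $Q$ be a polynomial of degree at most two with $Q(0)=1$ and Hessian $A$. Let $\mathcal K(Q)$ be the set of the $C^2$ functions near $0$ with $K=Q+o(|x|^2)$. Consider the mutually exclusive conditions
\begin{itemize}
\item[(A)] $\nabla Q(0)=0$, $\det A\neq0$, $n\ge7$ and $\tr A\le0$;
\item[(B)] $\nabla Q(0)=0$, $\det A=0$, and either $n=6$ and $\tr A<0$, or $n\ge7$ and $\tr A\le0$.
\end{itemize}

\begin{theorem}\label{T1} Let $n\ge3$.
\begin{itemize}
\item[\rm(i)] If neither {\rm(A)} nor {\rm(B)} holds, then for every $K\in\mathcal K(Q)$, every solution of \eqref{eq} has a removable singularity or is of (CGS) type.
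\item[\rm(ii)] If {\rm(A)} holds, then for every $K\in\mathcal K(Q)$, every solution has a removable singularity or is of (CGS) or (MB) type. Solutions of (MB) type exist for every $K\in\mathcal K(Q)$ if $\tr A<0$, and for some $K\in\mathcal K(Q)$ if $\tr A=0$.
\item[\rm(iii)] If {\rm(B)} holds, then for every $\sigma>0$ there are a polynomial $K\in\mathcal K(Q)$ and a (BC) solution with $\limsup_{x\to0}|x|^\sigma u(x)=\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
Part {\rm(i)} was known if $n\le5$, if $\nabla K(0)\ne0$, or if $n=6$ and $\det A\ne0$; see \cite{CL97,CL99,TZ06} and \cite[Theorem~1.1]{DY}. For invertible $A$, the a priori assertions of {\rm(i)} and {\rm(ii)} fall within the setting $\ell=2$ of \cite{Lin} and overlap with its results. At degenerate critical points, {\rm(i)} needs no flatness condition. Under {\rm(B)}, the answer for an individual $K$ depends on more than $Q$, as $K\equiv1$ shows; we do not classify these functions one by one.
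\end{remark}

Chains do not owe their existence to symmetry. For $n\ge7$ they appear, in particular, at every degenerate maximum of the simplest kind.

\begin{theorem}\label{T2}
Let $n\ge7$ and let $K$ be smooth, with $\nabla K(0)=0$ and $\Delta K(0)<0$. Suppose that $\ker\nabla^2K(0)=\R e_1$, and let $x'=\gamma(x_1)$ be the curve through $0$ on which $\nabla_{x'}K=0$. If $K(t,\gamma(t))=1-ct^4+o(t^4)$ with $c>0$, then \eqref{eq} has a (BC) solution with $u(\xi_j)\asymp|\xi_j|^{2-n}$.
\end{theorem}

Our last result separates analytic from smooth coefficients.

\begin{theorem}\label{T3}
{\rm(i)} If $K\in C^2$, then every solution satisfies $u(x)\le C(|x|^{-m}+|\nabla K(x)|^{-m})$ near $0$. If $K$ is analytic and $0$ is an isolated critical point, then $u=O(|x|^{-\sigma})$ for some $\sigma=\sigma(K)$.

{\rm(ii)} Let $n\ge6$ and let $\Theta:(0,1)\to(0,\infty)$ be continuous. There are a positive $K\in C^\infty(\R^n)$, equal to $1$ outside a compact set, and a positive solution of $-\Delta u=Ku^p$ in $\R^n\setminus\{0\}$ with $u=O(|x|^{2-n})$ at infinity and $\limsup_{x\to0}u(x)/\Theta(|x|)=\infty$.
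\end{theorem}

Part (ii) gives a conformal metric on $\mathbb S^n$ with exactly one singular point, whose scalar curvature extends to a smooth positive function on $\mathbb S^n$.

The main novelty is the construction of the chains. A polynomial cannot hold infinitely many bubbles at separate isolated critical points, so the bubbles have to hold each other. Each one is attracted by its neighbours on both sides. These forces almost cancel, and $\nabla K$ balances their difference, which can be much smaller than the errors in the usual reduced equations. We therefore take as an extra unknown the {\em tension} of the chain, that is, the flux of the stress tensor between consecutive bubbles. It obeys an exact conservation law, and only its leading term is needed. The reduced problem then splits into a lattice convolution system, whose symbol turns out to be invertible, and a slow planar system with a saddle.

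Our gluing scheme is of Lyapunov--Schmidt type. We borrow the use of weighted sup norms for many bubbles from Wei--Yan \cite{WY} and from Li--Wei--Xu \cite{LWX}, who placed infinitely many bubbles at the critical points of a periodic $K$. The use of local Pohozaev identities to remove the multipliers is as in Peng--Wang--Yan \cite{PWY}. For finite towers of bubbles in dimensions $n\ge7$, see Premoselli \cite{P}. Our upper bound exploits the convexity of $u^p$ and the sign of the dilation Jacobi field, as Han--Jiang--Wang--Xiong--Zhang \cite{H1} do for the Yamabe equation on a curved background. For that equation the upper bound holds when $n\le29$, and fails when $n\geq30$ for a smooth metric which is round to infinite order at the singular point \cite{H2}. Our analysis of the necks follows Chen--Lin \cite{CL99}.

\smallskip
\paragraph{Structure of the paper.}
Sect.~\ref{S2} contains the Pohozaev identities and states a gluing theorem, proved in the Appendix. In Sect.~\ref{S3} we prove Theorems~\ref{T0}, \ref{T1}(iii) and \ref{T2}. Sect.~\ref{S4} deals with \eqref{ub} and Theorem~\ref{T3}. In Sect.~\ref{S5} we study (MB) solutions, and in Sect.~\ref{S6} we finish the proof of Theorem~\ref{T1}.

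\section{Pohozaev identities and gluing}\label{S2}

Let $\omega:=|\mathbb S^{n-1}|$, $\langle y\rangle:=(1+|y|^2)^{1/2}$, and let $\Gamma$ be the fundamental solution of $-\Delta$. We set
$$M_0:=\frac1\crit\int_{\R^n}U^\crit,\qquad M_2:=\frac1\crit\int_{\R^n}y_1^2U^\crit,\qquad c_*:=2m^2\omega c_n^2 .$$
The functions $Z_0:=y\cdot\nabla U+mU$ and $Z_i:=\partial_iU$, $1\le i\le n$, span the kernel of $\Delta+pU^{p-1}$ in $D^{1,2}(\R^n)$, see \cite{BE}.

For a positive $C^1$ function $u$, let $S:=\nabla u\otimes\nabla u-(\frac12|\nabla u|^2-\frac1\crit Ku^\crit)\,\mathrm{Id}$. For a Lipschitz domain $\Omega\Subset\R^n\setminus\{0\}$ with outer normal $\nn$, define the {\em defects}
\begin{align*}
D_0(\Omega,\xi)&:=\int_{\partial\Omega}\big(S(x-\xi)+mu\nabla u\big)\cdot\nn-\frac1\crit\int_\Omega (x-\xi)\cdot\nabla K\,u^\crit,\\
D(\Omega)&:=\int_{\partial\Omega}S\nn-\frac1\crit\int_\Omega u^\crit\nabla K .
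\end{align*}
If $u\in C^2$, the Pohozaev identities say that
\begin{equation}\label{poh}
D_0(\Omega,\xi)=\int_\Omega(\Delta u+Ku^p)\big((x-\xi)\cdot\nabla u+mu\big),\qquad D(\Omega)=\int_\Omega(\Delta u+Ku^p)\nabla u .
\end{equation}
Suppose that $K=0$ and $u=a|x-\xi|^{-2m}+h$, with $h$ harmonic near a closed ball centred at $\xi$. The two boundary integrals do not depend on the radius, and letting it tend to $0$ shows that they equal
\begin{equation}\label{pole}
-2m^2\omega\,a\,h(\xi)\qquad\text{and}\qquad-2m\omega\,a\,\nabla h(\xi),\qquad\text{respectively}.
\end{equation}

Now let $n\ge6$. Let $\mathcal P$ be a countable product of compact convex subsets of Euclidean spaces, with the product topology. Suppose that points $\xi_j$, scales $\eps_j>0$ and a function $K\in C^1(\R^n)$ with $1/2\le K\le2$ depend continuously on $\pi\in\mathcal P$. Let $R_j>2$ be numbers independent of $\pi$. We put
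\begin{gather*}
y_j:=\frac{x-\xi_j}{\eps_j},\quad U_j:=U_{\xi_j,\eps_j},\quad W:=\sum_jU_j,\quad V_j:=\eps_j^{-m-2}\langle y_j\rangle^{-n-\frac12},\quad\delta_j:=R_j^{-1/5},\\
\mathcal C_j:=\{|y_j|\le R_j,\ |x|\ge\eps_j/R_j\},\qquad\mathcal A_j:=\{1\le|y_j|\le2\},
\end{gather*}
and we assume the following for all $\pi$ and $j$:
\begin{itemize}
\item[(G0)] $\sup_{\mathcal P}(|\xi_j|+R_j\eps_j)\to0$ as $j\to\infty$, $\sum_j\sup_{\mathcal P}\eps_j^m<\infty$, and $\mathcal A_j\subset\mathcal C_j$;
\item[(G1)] $W^p\le C_0\sum_iV_i$ in $\R^n\setminus\{0\}$;
\item[(G2)] $W\le(1+R_j^{-1})U_j$ and $|K-1|\le R_j^{-1}$ on $\mathcal C_j$.
\end{itemize}
Since $p\le2$, H\"older's inequality shows that (G1) holds if there are $d_j\ge\eps_j$ with
\begin{equation}\label{holder}
\sum_j\big(1+|x-\xi_j|/d_j\big)^{-3/2}\le C\quad\text{for all }x .
\end{equation}
Indeed, if $\vartheta_j$ is the $j$-th term, then $W^p\le(\sum\vartheta_j)^{p-1}\sum\vartheta_j^{1-p}U_j^p$ and $\vartheta_j^{1-p}U_j^p\le CV_j$.

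Let $\|\phi\|_*:=\sup(\langle y\rangle^{n-2}|\phi|+\langle y\rangle^{n-1}|\nabla\phi|)+[\nabla\phi]_{C^{0,1/2}(\R^n)}$. Let $\mathcal B$ be the product of the sets $\{\|\phi_j\|_*\le\delta_j\}$, each with the $C^1_{\rm loc}$ topology. With $(\pi,\phi)\in\mathcal P\times\mathcal B$ we associate
\begin{equation}\label{ansatz}
u:=\sum_j\eps_j^{-m}(U+\phi_j)(y_j).
\end{equation}
By (G0), $u$ depends continuously on $(\pi,\phi)$ in $C^1_{\rm loc}(\R^n\setminus\{0\})$. If all the $R_j$ are large, then $W/2\le u\le2W$. By (G2), $u=(1+O(\delta_j))U_j$ on $\mathcal C_j$. Hence, if $\Omega\supset\mathcal C_j$ and $W\le CU_j$ on $\Omega$, then
\begin{equation}\label{mom}
\int_{\R^n}\langle y_j\rangle^3\,\big|u^\crit\mathbf 1_\Omega-U_j^\crit\big|\,dx=O(\delta_j).
\end{equation}

\begin{theorem}\label{glue}
Assume {\rm(G0)--(G2)} with all $R_j\ge R_*(n,C_0)$. For every continuous map $\Psi:\mathcal P\times\mathcal B\to\mathcal P$, there is $(\pi,\phi)$ with $\Psi(\pi,\phi)=\pi$ such that $u\in C^2(\R^n\setminus\{0\})$ and:
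\begin{itemize}
\item[\rm(a)] $-\Delta u=Ku^p$ outside $\{0\}\cup\bigcup_j\mathcal A_j$;
\item[\rm(b)] the equation holds in $\mathcal A_j$ too, provided that $D_0(\Omega,\xi_j)=0$ and $D(\Omega')=0$ for some domains $\Omega,\Omega'$ which contain $\mathcal A_j$ and meet no other $\mathcal A_i$.
\end{itemize}
If all the $\xi_j$ lie on $\R e_1$ and $K$ is even in each of $x_2,\dots,x_n$, then the same holds with $\mathcal B$ restricted to functions having these symmetries.
\end{theorem}

In the symmetric case, $D(\Omega')$ is parallel to $e_1$ for symmetric $\Omega'$. When $K$ is only prescribed near $0$, we multiply $K-1$ by a radial cut-off function so that $1/2\le K\le2$ on $\R^n$.

\section{(BC) solutions}\label{S3}

After a rotation, Theorems~\ref{T0} and \ref{T1}(iii) follow from the next result, because $u(\xi_j)\asymp\eps_j^{-m}$.

\begin{proposition}\label{chain}
Let $A$ be a diagonal matrix with $Ae_1=0$, let $N$ be an integer, and let
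$$K(x)=1+\tfrac12Ax\cdot x-\beta x_1|x'|^2-x_1^N .$$
Suppose that either $n\ge6$, $\tr A<0$, $\beta=0$ and $N>2m/(m-1)$, or $n\ge7$, $\tr A=0$, $\beta=1$ and $N>5n$ is large enough. Then \eqref{eq} has a (BC) solution of the form \eqref{ansatz} with $\eps_j\asymp|\xi_j|^{(N-\beta)/2}$.
\end{proposition}

\subsection{The model chain and its linearisation}
Let $a:=-M_2\tr A$ if $\beta=0$, and $a:=2(n-1)M_2$ if $\beta=1$. Put $a_1:=2mM_0/(m+1)$ and $\zeta:=\sum_{k\ge1}k^{-2m}$. We define $\kappa,\nu>0$ and $q\in[0,1)$ by
$$\frac1\kappa=\frac{N-\beta}2-\frac N{2m}-1,\qquad\nu:=\kappa(N-1)-1=\kappa\Big(\frac{N(m+1)}{2m}+\frac\beta2\Big),\qquad q:=\frac{\kappa\beta}{2\nu}.$$
The positions, gaps, scales and tensions of the model chain are
$$\bar t_j:=\tau j^{-\kappa},\qquad\bar d_j:=\kappa\bar t_j/j,\qquad\bar\eps_j:=(a_1/a)^{1/2}\,\bar t_j^{\,(N-\beta)/2},\qquad\bar T_j:=a_1\bar t_j^{\,N}/\bar d_j .$$
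Thus $\bar T_j$ is a multiple of $j^{-\nu}$, and $\bar\eps_j/\bar d_j$ is a fixed multiple of $\tau^{1/\kappa}\bar t_j^{\,N/(2m)}$. We choose $\tau>0$ so that the first of the following identities holds; the others follow from the definitions:
\begin{equation}\label{model}
2\zeta c_*\Big(\frac{\bar\eps_j}{\bar d_j}\Big)^{2m}=a_1\bar t_j^{\,N}=a\bar t_j^{\,\beta}\bar\eps_j^{\,2},\qquad NM_0\bar t_j^{\,N-1}=(1-q)\frac{\nu\bar T_j}j,\qquad\frac{\beta a}2\bar\eps_j^{\,2}=q\frac{\nu\bar T_j}j .
\end{equation}

Let $\alpha,b\in\ell^\infty(\Z)$. They will be the relative variations of $\eps_j^m$ and of the gaps. For $i<l$, let $b_{il}=b_{li}$ be the mean of $b_i,\dots,b_{l-1}$. We define $\mathcal L=(\mathcal L_1,\mathcal L_2)$ by
\begin{align*}
\mathcal L_1(\alpha,b)_j&:=\Big(1-\frac2m\Big)\alpha_j+\frac1{2\zeta}\sum_{i\ne j}\frac{\alpha_i-2m\,b_{ij}}{|i-j|^{2m}},\qquad
\mathcal L_2(\alpha,b)_j:=\frac1\zeta\sum_{i\le j<l}\frac{\alpha_i+\alpha_l-(2m+1)b_{il}}{(l-i)^{2m+1}} .
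\end{align*}
This is a convolution operator with a summable kernel. On constant sequences it acts by the matrix
$$L_0=\begin{pmatrix}2-2/m&-2m\\2&-2m-1\end{pmatrix},\qquad\det L_0=2+\frac2m .$$

\begin{lemma}\label{symbol}
For $n\ge6$, the operator $\mathcal L$ has an inverse which is a convolution with a summable kernel.
\end{lemma}

\begin{proof}
By Wiener's lemma, it is enough to show that the symbol is invertible. For $|\vartheta|\le\pi$, set $c_k:=\cos(k\vartheta/2)$ and $\sigma_k:=\sin(k\vartheta/2)/(k\sin(\vartheta/2))$, with $\sigma_k=1$ at $\vartheta=0$. Write $\E[X]:=\zeta^{-1}\sum_{k\ge1}k^{-2m}X_k$. We use the mode $e^{\mathrm ij\vartheta}$ for $\alpha$ and $\mathcal L_1$, and the mode $e^{\mathrm i(j+1/2)\vartheta}$ for $b$ and $\mathcal L_2$. Averaging a mode over $k$ consecutive indices gives $\sigma_k$ times its value at the midpoint. So the symbol is
$$\begin{pmatrix}2\E[c^2]-2/m&-2m\,\E[\sigma c]\\2\,\E[\sigma c]&-(2m+1)\E[\sigma^2]\end{pmatrix},$$
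and half of its determinant is $\mathcal D:=2m\,\E[\sigma c]^2-(2m+1)(\E[c^2]-1/m)\,\E[\sigma^2]$. Since $0<\E[\sigma^2]\le1$, we have $\mathcal D>0$ if $\E[c^2]<1/m$. Otherwise, let $h:=1-1/\zeta$. As $\sum_{k\ge2}k^{-4}<1/12$, we have $h\le4^{2-m}/12$. From $|\sin k\vartheta|\le k|\sin\vartheta|$ we get $|\sigma_kc_k|\le c_1$, whence $\E[\sigma c]\ge(1-2h)c_1$ and
$$\mathcal D\ge2m(1-2h)^2c_1^2-(2m+1)\big((1-h)c_1^2+h-1/m\big).$$
The right-hand side is affine in $c_1^2\in[0,1]$. It is positive at $0$ because $h<1/m$. At $1$ it is at least $1+1/m-8mh$, which is positive because $8mh\le4/3$ for $m=2$ and $8mh\le5/6$ for $m\ge5/2$.
\end{proof}

\subsection{The parameter set}\label{S32}
We take $r>0$ small and then an integer $J$ large. Constants do not depend on $r$, $J$, $j$ or the parameters, and $o(1)$ tends to $0$ as $J\to\infty$, uniformly in $j$ and in the parameters. The bubbles are indexed by $j\ge J$. Let $\mathcal P$ be the set of the sequences $f=(f_j^1,f_j^2,f_j^3)_{j\in\Z}$ in $[-r,r]^3$ which vanish for $j<2J$.

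Given $f$, let $(\alpha^\circ,b^\circ):=\mathcal L^{-1}(f^1,f^2)$. We write $\dot z_j:=j(z_{j+1}-z_j)$, and look for bounded sequences $(z_j,w_j)_{j\ge J}$ such that, with $(\alpha_j^*,b_j^*):=L_0^{-1}(\beta z_j,w_j)$,
\begin{equation}\label{slow}
\dot z_j=\kappa\big(z_j-b^\circ_j-b_j^*\big),\qquad
\dot w_j=\nu\Big(w_j-(1-q)(N-1)z_j-\frac{2q}m(\alpha^\circ_{j+1}+\alpha_j^*)-f_j^3\Big).
\end{equation}
This is a linear system with a forcing term of size $O(r)$ and with the matrix
$$\begin{pmatrix}\kappa&0\\0&\nu\end{pmatrix}\begin{pmatrix}1+\frac{m\beta}{m+1}&-\frac{m-1}{m+1}\\[1mm]-(1-q)(N-1)+q\frac{2m+1}{m+1}&1-\frac{2qm}{m+1}\end{pmatrix}.$$
Its determinant is negative. For $\beta=q=0$ this is exactly the condition $N(m-1)>2m$. For $\beta=1$ it holds for large $N$, since $q\to0$ as $N\to\infty$. Hence \eqref{slow} splits into two scalar equations $\dot X_j=\mp\lambda_\mp X_j+h_j$ with $\lambda_\mp>0$. We solve the first one forwards from $X_J=0$, and the second one by
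$$X_j=-\sum_{i\ge j}\frac{h_i}i\prod_{l=j}^i\Big(1+\frac{\lambda_+}l\Big)^{-1}.$$
In both cases $|X_j|\le\sup|h|/\lambda_\mp$. Put $\alpha:=\alpha^\circ+\alpha^*$ and $b:=b^\circ+b^*$, with $\alpha_j^*=b_j^*=0$ for $j<J$. Then $z,w,\dot z,\dot w,\alpha,b$ are $O(r)$, and each of their terms is continuous on $\mathcal P$. The increments of $\alpha^*$ and $b^*$ are $O(1/j)$ for $j\geq J$. Therefore, for $j\ge2J$,
\begin{equation}\label{lin}
\begin{gathered}
\mathcal L_1(\alpha,b)_j-\beta z_j=f_j^1+o(1),\qquad\mathcal L_2(\alpha,b)_j-w_j=f_j^2+o(1),\\
w_j-\dot w_j/\nu-(1-q)(N-1)z_j-(2q/m)\alpha_{j+1}=f_j^3+o(1).
\end{gathered}
\end{equation}
We now define
$$t_j:=\bar t_j(1+z_j),\qquad\xi_j:=t_je_1,\qquad\mu_j=\eps_j^m:=\bar\eps_j^{\,m}(1+\alpha_j),\qquad T_j:=\bar T_j(1+w_j),\qquad R_j:=\bar t_j^{\,-N/n}.$$
By the first equation in \eqref{slow},
\begin{equation}\label{gap}
t_j-t_{j+1}=\bar d_j\big(1+b_j+o(1)\big)\in[\bar d_j/2,3\bar d_j/2].
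\end{equation}

Let $\kappa_0:=\min\{\kappa,1\}$ and $\theta:=(1+\kappa_0)/(2m)\le1/2$. Let $\rho(s)$ be the multiple of $s^{1+(1-\theta)/\kappa}$ for which $\rho(\bar t_j)=\bar d_jj^\theta$. With $s_j:=(t_j+t_{j+1})/2$, we introduce the balls, discs and cells
$$B_j:=B(\xi_j,\bar d_j/8),\quad\Sigma_j:=\{x_1=s_j,\ |x'|<\rho(s_j)\},\quad\Omega_j:=\{s_j<x_1<s_{j-1},\ |x'|<\rho(x_1)\}.$$
The exponent $\theta$ is chosen to make the flux through the lateral boundary of $\Omega_j$ negligible.

\subsection{Proof of Proposition~\ref{chain}}
We use the symmetric version of $\mathcal B$, and $u$ is given by \eqref{ansatz}. Put $g_j:=\bar\eps_j^{\,m}\bar d_j^{\,-2m}$. Then
\begin{equation}\label{g}
g_j\bar\eps_j^{\,m}=g_j^2\bar d_j^{\,2m}\asymp\bar t_j^{\,N},\qquad g_j^\crit=g_j^2\bar d_j^{\,-2}(\bar\eps_j/\bar d_j)^2=o(g_j^2\bar d_j^{\,-2}).
\end{equation}
The sequence $g_j$ is nondecreasing, because $m(N-\beta)\ge2N$.

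\begin{step}\label{st1}
Conditions {\rm(G0)--(G2)} hold. With $\rr:=1+|x'|/\bar d_j$, we have for $j\ge2J$
\begin{equation}\label{stress}
|\nabla u|^2+u^\crit\le Cg_j^2\bar d_j^{\,-2}\,\rr^{-4m}\quad\text{in }\overline{\Omega_j}\setminus B_j .
\end{equation}
\end{step}

\begin{proof}
Let $j\geq J$ and $|x_1-t_j|\le2\bar d_j$. Summing the gaps \eqref{gap}, we find that
\begin{equation}\label{dist}
\begin{cases}\bar d_j+|x-\xi_i|\asymp\bar d_j(|i-j|+\rr)&\text{if }j/2\le i\le2j,\\
|x-\xi_i|\ge c\,j\bar d_j\ge c\,i\bar d_i&\text{if }i>2j,\\
|x-\xi_i|\ge c\,i\bar d_i&\text{if }J\le i<j/2 .\end{cases}
\end{equation}
This gives \eqref{holder} with $d_j=\bar d_j$ on the segment $(0,t_J]e_1$, hence on its closure, hence everywhere by projection. So (G1) holds.

Suppose also that $x$ is at distance at least $\bar d_j/8$ from the centres over which we sum. For $k\in\{0,1\}$, the contributions of the three ranges in \eqref{dist} to $\sum_i\mu_i|x-\xi_i|^{-2m-k}$ are at most
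\begin{equation}\label{three}
Cg_j\bar d_j^{\,-k}\rr^{1-2m-k},\qquad Cg_j\bar d_j^{\,-k}j^{1-2m-k},\qquad C\sum_{J\le i<j/2}g_i\bar d_i^{\,-k}i^{-2m-k}.
\end{equation}
For the second one we used $\sum_{i>2j}\mu_i\le Cj\mu_j$, which holds since $\kappa(N-\beta)/2>1$. By the monotonicity of $g_i$ and $\bar d_j/\bar d_i\le(i/j)^{1+\kappa_0}$, the third one is at most
\begin{equation}\label{outer}
Cg_jJ^{1-2m}\ \text{ if }k=0,\qquad Cg_j\bar d_j^{\,-1}j^{-1-\kappa_0}\ \text{ if }k=1 .
\end{equation}

In particular, $\sum_{i\ne j}U_i\le Cg_j\le CU_j$ on $B_j$. We have $R_j\eps_j=o(\bar d_j)$, so that $\mathcal C_j=\{|y_j|\le R_j\}\subset B_j$, and (G0) holds. On $\mathcal C_j$,
$$\frac{W-U_j}{U_j}\le C\bar t_j^{\,N}R_j^{2m}=CR_j^{-2},\qquad R_j|K-1|\le C(R_j^3\eps_j^2+R_j\bar t_j^{\,N})\le C\bar t_j^{\,N/2-\beta}.$$
This proves (G2) for large $J$.

In $\overline{\Omega_j}$ we have $\rr\le Cj^\theta$, that is, $j^{-1-\kappa_0}\le C\rr^{-2m}$. So \eqref{three} and \eqref{outer} give the bound for $|\nabla u|^2$. For $u^\crit$, the first two terms in \eqref{three} are handled by \eqref{g} and $(2m-1)\crit\ge4m$. As to the third, for $i\le j$ we have
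$$g_i^\crit\le g_j^2\bar d_i^{\,-2}\le g_j^2\bar d_j^{\,-2}(i/j)^{2+2\kappa_0},\quad\text{so}\quad g_i\le\big(g_j^2\bar d_j^{\,-2}j^{-2-2\kappa_0}\big)^{1/\crit}\,i^2 .$$
Since $\sum i^{2-2m}<\infty$, we obtain \eqref{stress}.
\end{proof}

We write the first component of $D(\Omega_j)$ as
\begin{equation}\label{cons}
D(\Omega_j)\cdot e_1=\Phi_j-\Phi_{j-1}+G_j,\qquad\Phi_j:=-\int_{\Sigma_j}S_{11},\qquad G_j:=\int_{\partial'\Omega_j}S\nn\cdot e_1-\frac1\crit\int_{\Omega_j}u^\crit\partial_1K,
\end{equation}
where $\partial'\Omega_j$ is the lateral part of the boundary.

\begin{step}\label{st2}
For every fixed integer $L\geq1$ and all $j\ge2J$,
\begin{align}
D_0(B_j,\xi_j)&=a\,t_j^\beta\eps_j^2-c_*\sum_{0<|i-j|\le L}\frac{\mu_i\mu_j}{|t_i-t_j|^{2m}}+\big(O(L^{1-2m})+o(1)\big)\bar t_j^{\,N},\label{e1}\\
\Phi_j&=2c_*\sum_{j-L\le i\le j<l\le j+L}\frac{\mu_i\mu_l}{(t_i-t_l)^{2m+1}}+\big(O(L^{1-2m})+o(1)\big)\bar T_j,\label{e2}\\
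G_j&=NM_0t_j^{N-1}+\tfrac12\beta a\eps_j^2+o(\bar T_j/j).\label{e3}
\end{align}
\end{step}

\begin{proof}
Let $H:=c_n\sum_{|i-j|\le L}\mu_i|x-\xi_i|^{-2m}$. We have $\delta_i=o(1)$ and $\eps_i=o(\bar d_i)$. So \eqref{dist}--\eqref{outer} give, on $\partial B_j\cup\Sigma_j$,
$$|u-H|\le(CL^{1-2m}+o(1))g_j,\qquad|\nabla u-\nabla H|\le(CL^{-2m}+o(1))g_j/\bar d_j,\qquad u^\crit=o(g_j^2\bar d_j^{\,-2}).$$
By \eqref{pole}, the boundary integral in $D_0(B_j,\xi_j)$ gives the sum in \eqref{e1}, with the stated error. Next,
$$(x-\xi_j)\cdot\nabla K=Ax\cdot x-\beta\big(2t_j+3(x_1-t_j)\big)|x'|^2-N(x_1-t_j)x_1^{N-1}.$$
By \eqref{mom}, the volume term in $D_0(B_j,\xi_j)$ is $at_j^\beta\eps_j^2+O(\delta_j\eps_j^2+\eps_j^3+\eps_jt_j^{N-1})$. The error is $o(\bar t_j^{\,N})$, because $\delta_j=\bar t_j^{\,N/(5n)}=o(t_j^\beta)$ and $\eps_j=o(t_j)$. This proves \eqref{e1}.

On the whole hyperplane $\{x_1=s_j\}$ we have $|\nabla H|\le Cg_j\bar d_j^{\,-1}\rr^{-2m}$. Recall that $n-1=2m+1$ and $\bar T_j\asymp g_j^2\bar d_j^{\,2m-1}$. We split the integrals at $\rr=L$ and use \eqref{stress}. Up to the error in \eqref{e2}, we may then replace $u$ by $H$, $K$ by $0$ and $\Sigma_j$ by the hyperplane. The flux through the hyperplane is the sum of the fluxes \eqref{pole} around the poles $\xi_l$ with $l>j$. The interactions between two such poles cancel in pairs, and the remaining terms give \eqref{e2}.

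The area of $\partial'\Omega_j$ is $O(\bar d_j^{\,2m+1}j^{2m\theta})$, and $\rr\asymp j^\theta$ there. By \eqref{stress}, the lateral flux is $O(\bar T_jj^{-1-\kappa_0})$. Also by \eqref{stress}, for $k=0,1,2$,
\begin{equation}\label{tail}
\int_{\Omega_j\setminus B_j}|x-\xi_j|^ku^\crit\le C\bar t_j^{\,N}\bar d_j^{\,k}=o(\eps_j^k).
\end{equation}
Since $-\partial_1K=Nx_1^{N-1}+\beta|x'|^2$ and $\bar T_j/j\asymp\bar t_j^{\,N-1}$, we deduce \eqref{e3} from \eqref{mom} and \eqref{tail}.
\end{proof}

\begin{step}\label{st3}
End of the proof of Proposition~\ref{chain}.
\end{step}

\begin{proof}
Set $\mathcal E_j:=0$ for $j<2J$, and for $j\ge2J$ set
$$\mathcal E_j:=\Big(-\frac{D_0(B_j,\xi_j)}{a_1\bar t_j^{\,N}},\ \frac{\Phi_j-T_j}{\bar T_j},\ \frac{j\,(T_j-T_{j+1}-G_{j+1})}{\nu\bar T_j}\Big).$$
Each $\mathcal E_j$ is continuous on $\mathcal P\times\mathcal B$. For $j-L\le i<l\le j+L$, \eqref{gap} gives $t_i-t_l=(l-i)\bar d_j(1+b_{il}+o(1))$. For $|i-j|\le L$ we have $\mu_i=\bar\eps_j^{\,m}(1+\alpha_i+o(1))$. Moreover,
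$$T_j-T_{j+1}=\frac{\nu\bar T_j}j\Big(1+w_j-\frac{\dot w_j}\nu+o(1)\Big),\qquad\sum_{i\le j<l}(l-i)^{-2m-1}=\zeta .$$
We insert these relations into \eqref{e1}--\eqref{e3} and expand to first order. The terms of order zero cancel by \eqref{model}, and those of order one are the left-hand sides of \eqref{lin}, up to $O(L^{1-2m})+o(1)$. The remainders are $O(r^2)$, uniformly in $L$. Since $L$ is arbitrary,
\begin{equation}\label{final}
\mathcal E_j=f_j+O(r^2)+o(1).
\end{equation}
For $r$ small and then $J$ large, $\Psi(f,\phi):=f-\mathcal E$ therefore takes its values in $\mathcal P$. Theorem~\ref{glue} yields a point where $\mathcal E=0$. By \eqref{cons} and symmetry, $D_0(B_j,\xi_j)=0$ and $D(\Omega_j)=0$ for all $j>2J$. So the equation holds outside the origin and finitely many annuli $\mathcal A_j$, which are at a positive distance from $0$. The solution is of (BC) type by \eqref{gap}.
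\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
By a dilation, we may take $c=1$. We use the construction above with $A=\nabla^2K(0)$, $\beta=0$ and $N=4$, and with no symmetry in $\mathcal B$. Let $A'$ be the restriction of $A$ to $e_1^\perp$, which is invertible. We add parameters $\eta_j\in\R^{n-1}$ with $|\eta_j|\le r^2$ for $j\geq2J$, set $\eta_j=0$ for $j<2J$, and take
$$\xi_j:=(t_j,\gamma(t_j)+\eps_j\eta_j).$$
Since $\gamma(t)=O(t^2)$ and $\eps_j\asymp t_j^2$, each centre has moved by $O(\eps_j)=o(\bar d_j)$. We still have $|K-1|\le C(|x'|^2+x_1^4)$. Hence Step~\ref{st1}, \eqref{tail} and the boundary integrals in Step~\ref{st2} are unaffected. Only the volume integrals need to be computed again.

We have $\partial_1K(t,\gamma(t))=\frac d{dt}K(t,\gamma(t))$ and $\nabla\partial_1K=O(|x|)$. Therefore
$$\partial_1K(\xi_j)=-4t_j^3\big(1+O(r^2)+o(1)\big),\qquad\nabla_{x'}K(\xi_j)=\eps_j(A'\eta_j+o(1)).$$
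We expand $\nabla K$ to first order at $\xi_j$. By \eqref{mom} and \eqref{tail}, on $B_j$ and on $\Omega_j$ the measure $u^\crit dx/\crit$ has mass $M_0+o(1)$, first moments $o(\eps_j)$ and second moments $\eps_j^2(M_2\mathrm{Id}+o(1))$ about $\xi_j$. So \eqref{e1} holds. So does \eqref{e3}, with an additional error $O(r^2t_j^3)+o(t_j\eps_j)+O(\eps_j^2)=(O(r^2)+o(1))\bar T_j/j$. Thus \eqref{final} remains true.

Let $D'(\Omega_j)$ consist of the last $n-1$ components of $D(\Omega_j)$. By \eqref{stress}, its boundary part is $O(\bar T_j)=O(\eps_j^2/\bar d_j)=o(\eps_j)$. Hence $D'(\Omega_j)=-\eps_j(M_0A'\eta_j+o(1))$. We complete $\Psi$ by the components $\eta_j+(M_0\eps_jA')^{-1}D'(\Omega_j)=o(1)$, and conclude as in Step~\ref{st3}. \qed

\section{Upper bounds}\label{S4}

\subsection{A priori estimates}
Let $K\in C^2$ and let $u$ be a solution of \eqref{eq}. By Brezis--Lions \cite{BL}, $u^p$ is integrable near $0$ and $-\Delta u-Ku^p$ is a nonnegative multiple of the Dirac mass. This multiple is zero, since $\Gamma^p$ is not integrable near $0$. So the equation holds across $0$ in the sense of distributions.

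\begin{proposition}\label{upper}
Let $\varrho$ be a $1$-Lipschitz function near $0$ with $0\le\varrho(x)\le|x|$. Suppose that $\limsup_{x\to0}\varrho^mu=\infty$. Then either $n=6$ and $\Delta K(0)<0$, or $n\ge7$ and $\Delta K(0)\le0$. Moreover, there are $\xi_k\to0$ with $\varrho(\xi_k)>0$ and $|\nabla K(\xi_k)|=o(\varrho(\xi_k))$.
\end{proposition}

\begin{proof}
Take $x_k\to0$ with $\varrho(x_k)^mu(x_k)\to\infty$. We maximise $(\varrho(x_k)/2-|x-x_k|)^mu(x)$ over $B(x_k,\varrho(x_k)/2)$ and rescale at the maximum point. By \cite{CGS}, a subsequence converges to a bubble in $C^2_{\rm loc}(\R^n)$. Since a bubble has a nondegenerate maximum, we obtain critical points $\xi=\xi_k\to0$ of $u$ and scales $\eps=\eps_k=o(\varrho(\xi_k))$ such that
$$v(y):=K(\xi)^{1/(p-1)}\eps^mu(\xi+\eps y)\to U\ \text{ in }C^2_{\rm loc}(\R^n),\qquad v(0)=U(0),\quad\nabla v(0)=0 .$$
We omit the index $k$.

For small $s$, the function $h_s:=u-\Gamma*(Ku^p\mathbf 1_{B(0,s)})$ is harmonic and bounded in $B(0,s)$. Fix such an $s_0$. As $s\to0$, $h_s(0)$ increases to $h_{s_0}(0)+\int_{B(0,s_0)}\Gamma Ku^p$. This limit is at least the mean of $u$ on $\partial B(0,s_0/2)$. So we can fix $s$ with $h_s(0)>0$. On $\Omega:=\{y:|\xi+\eps y|<s\}$, put
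$$\widetilde K(y):=\frac{K(\xi+\eps y)}{K(\xi)},\quad\widetilde h(y):=K(\xi)^{\frac1{p-1}}h_s(\xi+\eps y),\quad\phi:=v-U,\quad\mathcal N:=v^p-U^p-pU^{p-1}\phi,$$
and extend $\widetilde K,\widetilde h,\mathcal N$ by $0$ outside $\Omega$. By convexity, $\mathcal N\ge0$. Let $\psi:=\Gamma*(\widetilde Kv^p\mathbf 1_\Omega)-U$. Then $\phi=\psi+\eps^m\widetilde h$ in $\Omega$, and in $\R^n$
\begin{equation}\label{F}
-\Delta\psi-pU^{p-1}\psi=F:=\widetilde K\mathcal N+(\widetilde K-1)(U^p+pU^{p-1}\psi)+p\eps^m\widetilde K\widetilde hU^{p-1}.
\end{equation}
Fix $1<q<n/(n-2)$ and put
$$\|\psi\|:=\Big(\int|\psi/U|^qU^\crit\Big)^{1/q},\qquad I:=\int\widetilde K\mathcal NU\ge0,\qquad X:=I+\eps|\nabla K(\xi)|+\eps^2+\eps^m .$$
These quantities are finite. The function $\widetilde K-1$ is uniformly bounded, and it is $O(\eps|\nabla K(\xi)||y|+\eps^2|y|^2)$ on $\R^n$. By H\"older's inequality, $\int|F|U\le CX+o(\|\psi\|)$.

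Under the stereographic projection, \eqref{F} becomes the equation $(-\Delta_{\mathbb S^n}-n)(\psi/U)=cF/U^p$ on the whole sphere, whose volume element is a multiple of $U^\crit dy$. The Green operator of $-\Delta_{\mathbb S^n}-n$, modulo the kernel, maps $L^1$ to $L^q$. Hence
\begin{equation}\label{orth}
\int FZ_a=0\quad(0\le a\le n),\qquad\inf_{Z\in\operatorname{span}\{Z_a\}}\|\psi-Z\|\le CX+o(\|\psi\|).
\end{equation}
On fixed balls we have $|\Delta\phi|\le C(|\phi|+X)$. So the interior estimates give
\begin{equation}\label{loc}
\|\phi\|_{C^{1,1/2}(B(0,L))}\le C_L(\|\psi\|+X)\quad\text{for every }L\text{ and large }k.
\end{equation}

We claim that $\|\psi\|=O(X)$. If not, by \eqref{orth} and \eqref{loc}, a subsequence of $\phi/\|\psi\|$ converges in $C^1_{\rm loc}$ to some $Z\in\operatorname{span}\{Z_a\}$ with $\|Z\|=1$. But $Z(0)=0$ and $\nabla Z(0)=0$, which force $Z=0$. This proves the claim.

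It follows that $\mathcal N\le C_L\phi^2=o(X)$ on $B(0,L)$. The functions $Z_a/U$ are bounded, and at infinity they tend to $-m$ if $a=0$ and to $0$ otherwise. Since $\mathcal N\geq0$, we get
$$\int\widetilde K\mathcal NZ_0=-mI+o(X),\qquad\int\widetilde K\mathcal NZ_i=o(X)\quad(1\le i\le n).$$
Integration by parts gives $\int y_i^2U^pZ_0=-2M_2$, $\int y_iU^pZ_i=-M_0$ and $p\int U^{p-1}Z_0=-m\int U^p$. With Taylor's formula for $K$ and dominated convergence, the identities in \eqref{orth} become
$$mI+M_2\Delta K(0)\,\eps^2+mh_s(0)\,\eps^m\int U^p=o(X),\qquad\eps|\nabla K(\xi)|=o(X).$$
Consequently $X=O(\eps^2+\eps^m)$. Since $I\ge0$ and $h_s(0)>0$, the first relation is impossible if $m<2$. It gives $\Delta K(0)<0$ if $m=2$, and $\Delta K(0)\le0$ if $m>2$. In these cases, the second relation gives $|\nabla K(\xi)|=o(\eps)=o(\varrho(\xi))$.
\end{proof}

Taking $\varrho(x)=|x|$, we see that
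\begin{equation}\label{notB}
\text{if (B) fails and $K\in\mathcal K(Q)$, then every solution satisfies \eqref{ub}.}
\end{equation}

\subsection{Proof of Theorem~\ref{T3}}
For (i), we apply Proposition~\ref{upper} with $\varrho=\min\{|x|,c|\nabla K|\}$ and $c$ small. Its last conclusion cannot hold, so $\varrho^mu$ is bounded near $0$. At an isolated critical point of an analytic function, the \L ojasiewicz inequality bounds $|\nabla K|$ from below by a power of $|x|$.

For (ii), we glue pairs of bubbles. Let $0\leq\chi\leq1$ be smooth and radial, equal to $1$ on $B(0,1/8)$ and supported in $B(0,1/4)$. Let $a:=2(n-1)M_2$ and $s_k:=2^{-k}$ for $k\ge k_0$. We link $d_k>0$ and $\bar\eps_k>0$ by $c_*(\bar\eps_k/d_k)^{2m}=a\bar\eps_k^{\,2}$, and choose $d_k$ so small that
$$d_k+\bar\eps_k/d_k\le s_k^k,\qquad\bar\eps_k^{\,-m}\ge k\max_{[s_k,2s_k]}\Theta .$$
The parameters are $\alpha_k^\pm\in[-r,r]$ and $\lambda_k^\pm\in[-\Lambda,\Lambda]$. The centres are $\xi_k^\pm:=(s_k\pm d_k/2)e_1$, the scales are $\bar\eps_k\exp\alpha_k^\pm$, and $R_k:=\bar\eps_k^{\,-2/n}$. Let $q_k$ be the polynomial of degree at most two with $q_k(s_k)=0$ and $q_k'(s_k\pm d_k/2)=\lambda_k^\pm\bar\eps_k^{\,2}/d_k$. We set
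$$K(x):=1-\chi(x)|x'|^2+\sum_{k\ge k_0}\chi\Big(\frac{x-s_ke_1}{s_k}\Big)q_k(x_1).$$
The coefficients of $q_k$ are $O(\Lambda s_k^{2k})$, so $K\in C^\infty(\R^n)$. Below, $o(1)$ refers to $k_0\to\infty$, with $r$ and $\Lambda$ fixed.

On $B_k^\pm:=B(\xi_k^\pm,d_k/4)$, the other bubble of the pair has size $\bar\eps_k^{\,m}d_k^{-2m}\asymp\bar\eps_k^{\,2-m}\ge1$. The other pairs contribute $o(1)$ to $u$ and $\nabla u$. Thus (G0), \eqref{holder} and (G2) hold as in Step~\ref{st1}. By \eqref{pole} and \eqref{mom},
\begin{align*}
D_0(B_k^\pm,\xi_k^\pm)&=a\bar\eps_k^{\,2}\big(2\alpha_k^\pm-m(\alpha_k^++\alpha_k^-)+O(r^2)+o(1)\big),\\
D(B_k^\pm)\cdot e_1&=\bar\eps_k^{\,2}d_k^{-1}\big(-M_0\lambda_k^\pm+O(1)+o(1)\big).
\end{align*}
The term $O(1)$ is the boundary integral, and its bound does not depend on $\Lambda$. The linear map $\mathcal M$ of $\alpha_k=(\alpha_k^+,\alpha_k^-)$ in the first line has the eigenvalues $2$ and $2-2m$, so it is invertible. We define $\Psi$ by
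$$\alpha_k\mapsto\alpha_k-(a\bar\eps_k^{\,2}\mathcal M)^{-1}\big(D_0(B_k^\pm,\xi_k^\pm)\big)_\pm,\qquad\lambda_k^\pm\mapsto\lambda_k^\pm+\frac{d_k\,D(B_k^\pm)\cdot e_1}{M_0\bar\eps_k^{\,2}} .$$
It maps into $\mathcal P$ if $r$ is small, $\Lambda$ is large and then $k_0$ is large. By the symmetric version of Theorem~\ref{glue}, we obtain a solution in all of $\R^n\setminus\{0\}$. It satisfies $W/2\le u\le2W$, which gives both the decay at infinity and $u(\xi_k^+)\ge ck\,\Theta(|\xi_k^+|)$. \qed

\section{(MB) solutions}\label{S5}

\subsection{Necessary conditions}
Let $u$ satisfy \eqref{eq} and \eqref{ub}, and let $\bar u(r)$ be its mean on $\partial B(0,r)$. The Harnack inequality and the gradient estimates give $u\asymp\bar u(r)$ and $|\nabla u|\le C\bar u(r)/r$ for $r/2\le|x|\le2r$. The function $w(t):=e^{-mt}\bar u(e^{-t})$ is bounded and satisfies
\begin{equation}\label{ode}
w''=(m^2-V)w,\qquad0\le V\le Cw^{p-1}.
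\end{equation}

\begin{proposition}\label{nec}
If $K\in C^2$ and \eqref{eq} has an (MB) solution, then $n\ge7$, $\nabla K(0)=0$ and $\Delta K(0)\le0$.
\end{proposition}

\begin{proof}
Fix $0<w_*<\limsup w$ such that $V\le3m^2/4$ wherever $w\le w_*$. There are local minimum points $t_k\to\infty$ with $w(t_k)\to0$. Let $s_k$ be the first time after $t_k$ at which $w=w_*$, and put $r_k:=e^{-t_k}$ and $\eps_k:=e^{-s_k}$.

On $[t_k,s_k]$, the function $z:=w'/w$ solves $z'=m^2-V-z^2$ with $z(t_k)=0$. Hence $\frac m2\tanh\frac{m(t-t_k)}2\le z\le m$. It follows that $w(t)\le Ce^{-m(s_k-t)/2}$, and so $\int_{t_k}^{s_k}V\le C$. Then $m\int(m-z)\le\int(z'+V)\le C$, and therefore
\begin{equation}\label{neck}
w(t)\asymp e^{-m(s_k-t)}\quad\text{on }[t_k,s_k].
\end{equation}
In particular $\eps_k=o(r_k)$. Since $u$ is superharmonic and $\limsup w>0$, we have $\bar u(r)\to\infty$ as $r\to0$. Thus
\begin{equation}\label{big}
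w(t_k)^2/\eps_k^m\asymp\bar u(r_k)\to\infty .
\end{equation}
By \eqref{neck}, $v_k:=\eps_k^mu(\eps_k\cdot)\le C\min\{|y|^{-m},|y|^{-2m}\}$ for $|y|\le r_k/\eps_k$. A subsequence converges locally to a positive solution of \eqref{flat} with the same bound. By \cite{CGS}, the limit is a bubble $U_{\eta,\lambda}$.

Every limit of $u(r_k\cdot)/\bar u(r_k)$ is positive and harmonic in $\R^n\setminus\{0\}$. As $w'(t_k)=0$, it equals $(1+|y|^{-2m})/2$. We apply \eqref{poh} on $\{r_l<|x|<r_k\}$ and let $l\to\infty$. Using \eqref{pole}, we obtain
\begin{equation}\label{pk}
-\Big(\frac{m^2\omega}2+o(1)\Big)w(t_k)^2=\frac1\crit\int_{B(0,r_k)}x\cdot\nabla K\,u^\crit .
\end{equation}
Let $\ell=1$ if $\nabla K(0)\ne0$, and $\ell=2$ otherwise. By \eqref{pk} and the bound on $v_k$, we have $w(t_k)^2=O(\eps_k^\ell)$. So the flux of $S$ through $\partial B(0,r_k)$ is $O(w(t_k)^2/r_k)=o(\eps_k^{\ell-1})$, and the second identity in \eqref{poh} gives
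$$\lim_{l\to\infty}\int_{r_l<|x|<r_k}u^\crit\nabla K=o(\eps_k^{\ell-1}).$$
If $\ell=1$, the scalar product of the left-hand side with $\nabla K(0)$ stays above a positive constant, which is absurd. So $\ell=2$, and dominated convergence gives $\nabla^2K(0)\eta=0$. The right-hand side of \eqref{pk} is then $(\lambda^2M_2\Delta K(0)+o(1))\eps_k^2$. Hence $\Delta K(0)\le0$. Finally, \eqref{big} and $w(t_k)^2=O(\eps_k^2)$ give $m>2$.
\end{proof}

\subsection{Existence of (MB) solutions}

\begin{proposition}\label{tower}
Assume {\rm(A)}. If $\tr A<0$, let $K\in\mathcal K(Q)$ be arbitrary and put $\gamma:=2$. If $\tr A=0$, let $K:=Q-|x|^\gamma$ with $\gamma:=2+1/(20n)$. Then \eqref{eq} has an (MB) solution.
\end{proposition}

\begin{proof}
Note that $\gamma<m$. In the two cases, respectively, put
$$g(\eta):=-M_2\tr A\qquad\text{and}\qquad g(\eta):=\frac\gamma\crit\int y\cdot(y+\eta)|y+\eta|^{\gamma-2}U^\crit\,dy .$$
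Fix $\eta_*\in(0,1/2)$ such that $g(\eta)>0$ for $|\eta|\le\eta_*$. The parameters are $\lambda_j\in[1/\Lambda,\Lambda]$ and $\eta_j\in\R^n$ with $|\eta_j|\le\eta_*$, for $j\ge1$. Starting from $\eta_0=0$ and a small $\eps_0$, we define $\eps_j$ and $\xi_j$ by
$$I_j:=(\eps_j/\eps_{j-1})^m=\lambda_j\eps_j^\gamma,\qquad\xi_j:=\eps_j\eta_j .$$
Here $o(1)$ refers to $\eps_0\to0$, with $\Lambda$ fixed. We have $\log\eps_j=(m/(m-\gamma))^j(\log\eps_0+O(1))$. So $R_j:=(\sup_{\mathcal P}\eps_j)^{-1/n}$ satisfies $\eps_j^{-1/(2n)}\le R_j\le\eps_j^{-1/n}$, and $\delta_j=o(\eps_j^{\gamma-2})$.

Condition (G0) is clear. As $U_j\asymp\eps_j^m(\eps_j+|x|)^{-2m}$ and $\eps_j\le\eps_{j-1}/2$, we have $W\le C\max U_j$, which gives (G1). On $\mathcal C_j$, with $I_0:=0$,
$$(W-U_j)/U_j\le C(I_j+I_{j+1})R_j^{4m}\le C\Lambda R_j^{-4},\qquad|K-1|\le CR_j^2\eps_j^2 .$$
So (G2) holds.

For $j\ge1$, let $r_j:=(\eps_j\eps_{j-1})^{1/2}$ and $\Omega_j:=\{r_{j+1}<|x|<r_j\}$. Then $\mathcal C_j\subset\Omega_j$ and $W\le CU_j$ on $\Omega_j$. Near $|y|=1$, in the $C^1$ norm,
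$$\eps_{j-1}^mu(r_jy)=c_n|y|^{-2m}+U(\eta_{j-1})+o(1).$$
Put $k_j:=2m^2\omega c_nU(\eta_{j-1})$. By \eqref{pole}, the outer sphere contributes $-(k_j+o(1))I_j$ to $D_0(\Omega_j,\xi_j)$. The inner sphere contributes $O(I_{j+1}\eps_j/r_{j+1})=o(\eps_j^\gamma)$. The boundary part of $D(\Omega_j)$ is $O(I_j/r_j+I_{j+1}/r_{j+1})=o(\eps_j)$. The volume integrals are given by \eqref{mom}; when $\tr A=0$, the contribution of $Q$ to $D_0$ is $O(\delta_j\eps_j^2)=o(\eps_j^\gamma)$. We find that
$$D_0(\Omega_j,\xi_j)=\eps_j^\gamma\big(g(\eta_j)-k_j\lambda_j+o(1)\big),\qquad D(\Omega_j)=-\eps_j\big(M_0A\eta_j+o(1)\big).$$
Define $\Psi$ by
$$\lambda_j\mapsto\lambda_j+\frac{D_0(\Omega_j,\xi_j)}{k_j\eps_j^\gamma}=\frac{g(\eta_j)}{k_j}+o(1),\qquad\eta_j\mapsto\eta_j+(M_0\eps_jA)^{-1}D(\Omega_j)=o(1).$$
It maps into $\mathcal P$ if $\Lambda$ is large and then $\eps_0$ is small. Theorem~\ref{glue} gives a solution in $B(0,r_1)\setminus\{0\}$ with $u\asymp W$. Hence $|x|^mu$ is bounded, it is bounded away from $0$ on the spheres $|x|=\eps_j$, and it tends to $0$ on the spheres $|x|=r_j$.
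\end{proof}

\section{(CGS) solutions}\label{S6}

The next lemma goes back to \cite{CGS,KMPS,TZ06}. We include a short proof.

\begin{lemma}\label{tri}
Let $K\in C^2$. A solution which satisfies \eqref{ub} has a removable singularity, or is of (CGS) or (MB) type.
\end{lemma}

\begin{proof}
If $\liminf w=0<\limsup w$, then $u$ is of (MB) type. If $w\to0$, then \eqref{ode} and the maximum principle give $w=O(e^{-(m-\delta)t})$, that is, $u=O(|x|^{-\delta})$, for every $\delta>0$. The singularity is then removable by elliptic regularity.

Suppose that $\liminf w>0$, and let $v(t,\vartheta):=e^{-mt}u(e^{-t}\vartheta)$ for $\vartheta\in\mathbb S^{n-1}$. By \cite{CGS}, every limit of the translates of $v$ as $t\to\infty$ is a Fowler profile $\psi(t)$. So $\widetilde v:=v-w$ satisfies $z(t):=\max|\widetilde v(t,\cdot)|\to0$, and
$$-\partial_t^2\widetilde v-\Delta_\vartheta\widetilde v+(m^2-pw^{p-1})\widetilde v=O(z^2+e^{-t}).$$
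We claim that, for some $L$, we have $z(t)\le\frac12\max_{|s-t|\le L}z(s)+Le^{-t}$ for all $t\ge2L$. If not, for some $t_k\to\infty$ the functions $\widetilde v(t_k+\cdot)/z(t_k)$ converge to a bounded nonzero solution, with zero spherical means, of the equation linearised at some $\psi$. Each of its coefficients $f$ in spherical harmonics solves $f''=(\lambda+m^2-p\psi^{p-1})f$ with $\lambda\ge n-1$. For $\lambda=n-1$, this equation has the positive solutions $e^{\pm t}(m\psi\pm\psi')$. The quotient of $f$ by their sum tends to $0$ at $\pm\infty$, so it vanishes by the maximum principle. This contradiction proves the claim.

By iteration, $z=O(e^{-ct})$ for some $c>0$. Hence $w''=m^2w-w^p+O(e^{-ct})$, after decreasing $c$, and the energy $E(t)$ of $w$ converges exponentially to that of a Fowler orbit. If this orbit is the constant one, then $w$ converges. Otherwise we use energy and angle coordinates near the orbit. The derivative of the angle is a smooth function of $E(t)$, up to $O(e^{-ct})$. So the angle is an affine function of $t$, up to $o(1)$. In both cases $u$ is of (CGS) type.
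\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Part (iii) follows from Proposition~\ref{chain}. If (B) fails, then \eqref{notB} and Lemma~\ref{tri} leave only removable, (CGS) and (MB) singularities. Together with Proposition~\ref{tower}, this gives (ii). If (A) fails too, then Proposition~\ref{nec} excludes (MB) solutions, which gives (i).
\end{proof}

\section{Appendix}

Here we prove Theorem~\ref{glue}. We share the nonlinearity among the bubbles, so that only the linear theory of a single bubble is needed.

\begin{step}The linear problem.\end{step}

Fix a radial function $0\le\chi\in C_c^\infty(\{1<|y|<2\})$ with $\chi\not\equiv0$, and let $Y_a:=\chi Z_a$. The matrix $(\int Y_aZ_b)$ is diagonal and positive definite. Put
$$\|f\|_{**}:=\sup_y\langle y\rangle^{n+1/4}\|f\|_{L^{2n}(B(y,1))}.$$
Direct estimation of the potential and the local $W^{2,2n}$ estimates give $\|\Gamma*f\|_*\le C\|f\|_{**}$. The map $\mathcal G\phi:=\Gamma*(pU^{p-1}\phi)$ is compact for the norm $\|\cdot\|_*$, because $U^{p-1}\phi$ decays like $\langle y\rangle^{-n-2}$. The kernel of $\mathrm{Id}-\mathcal G$ is spanned by the $Z_a$. By the Fredholm alternative, its range is $\{g:\int U^{p-1}Z_ag=0\text{ for all }a\}$. Moreover, $\int pU^{p-1}Z_a\,\Gamma*f=\int Z_af$. So for every $f$ with $\|f\|_{**}<\infty$ there are unique $\phi=:\mathcal Tf$ and $k_a\in\R$ with
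$$-\Delta\phi-pU^{p-1}\phi=f-\sum_ak_aY_a,\qquad\int\phi Y_a=0\ \text{ for all }a,\qquad\|\phi\|_*\le C\|f\|_{**}.$$
By uniqueness, $\mathcal T$ commutes with the coordinate reflections.

\begin{step}The fixed point.\end{step}

By (G2), the sets $\mathcal C_j$ are disjoint. Let $\theta_j$ be equal to $1$ on $\mathcal C_j$, to $0$ on the other $\mathcal C_i$, and to $V_j/\sum_iV_i$ elsewhere. Then $\sum\theta_j=1$ in $\R^n\setminus\{0\}$, and $\theta_jKu^p\le CV_j$ by (G1) and (G2). Define
$$f_j(y):=\eps_j^{m+2}(\theta_jKu^p)(\xi_j+\eps_jy)-U^p-pU^{p-1}\phi_j .$$
We have $|f_j|\le C\langle y\rangle^{-n-1/2}$ almost everywhere. On the image of $\mathcal C_j$, (G2) gives $|f_j|\le C(R_j^{-1}+\delta_j^2)U^p$. The complement of this image lies in the union of $\{|y|>R_j\}$ and a ball of radius $1/R_j$. Therefore
$$\|\mathcal Tf_j\|_*\le C\big(R_j^{-1/4}+R_j^{-1/2}+R_j^{-1}+\delta_j^2\big)\le\delta_j$$
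if $R_*$ is large. Thus $(\pi,\phi)\mapsto(\Psi(\pi,\phi),(\mathcal Tf_j)_j)$ maps $\mathcal P\times\mathcal B$ into itself. This set is convex, metrisable and, by the Arzel\`a--Ascoli theorem, compact.

Along a convergent sequence in $\mathcal P\times\mathcal B$, each $f_j$ converges almost everywhere. Indeed, by (G0) the series involved converge locally uniformly in $\R^n\setminus\{0\}$ and the family $(\mathcal C_i)$ is uniformly locally finite there, while each $\partial\mathcal C_i$ is a null set. By the bound $C\langle y\rangle^{-n-1/2}$, the convergence holds for the norm $\|\cdot\|_{**}$. So the map is continuous, and it has a fixed point by the Schauder--Tychonoff theorem. Summing the equations for the functions $U+\phi_j$, we get
$$\Delta u+Ku^p=\sum_j\sum_ak_{j,a}\,\eps_j^{-m-2}Y_a(y_j)\quad\text{in }\R^n\setminus\{0\}.$$
Then $u\in C^2$ by elliptic regularity, and (a) holds.

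\begin{step}Removal of the multipliers.\end{step}

Let $v(y):=\eps_j^mu(\xi_j+\eps_jy)$ and $Y:=\sum_ak_{j,a}Y_a$. Under the hypothesis of (b), the identities \eqref{poh} give
$$\int Y\,(y\cdot\nabla v+mv)=0,\qquad\int Y\,\nabla v=0 .$$
On the support of $\chi$ we have $v=U+O(\delta_j)$. After an integration by parts, we obtain $k_{j,a}\int Y_aZ_a=O(\delta_j\max_b|k_{j,b}|)$ for every $a$. If $R_*$ is large, all the $k_{j,a}$ vanish, which proves (b). In the symmetric case, every step preserves the symmetries. \qed

\end{document}
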